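\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{The Horowitz-Myers inequality in the presence of black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Penrose inequality relative to the AdS soliton in dimension $3 \leq n \leq 7$. The mass exceeds the Horowitz-Myers mass by at least $4\pi A/\sigma$, where $A$ is the least area enclosing the black holes and $\sigma$ is the length of the distinguished circle at infinity. More generally, we find the optimal lower bound for the mass per unit boundary volume in terms of the enclosing area per unit boundary volume.
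\end{abstract}

\maketitle

\section{Introduction}

The AdS soliton is a static vacuum spacetime with negative cosmological constant. Its time slices are complete, have a flat torus at infinity, and have negative mass. Horowitz and Myers \cite{HM} conjectured in 1998 that it is the ground state for its boundary conditions. For time-symmetric data of dimension $3 \leq n \leq 7$, Brendle and Hung proved the conjectured mass bound in \cite{BH1} and characterized the case of equality in \cite{BH2}.

For asymptotically flat manifolds, the positive mass theorem is refined by the Penrose inequality, which states how much mass a horizon of given area must carry \cite{HI,Bray,BL,BZ}. A version for three-dimensional asymptotically hyperbolic manifolds with spherical infinity appears in the recent preprint \cite{OpenAI}. For toroidal infinity, the standard conjecture compares the mass with that of a Kottler black hole \cite{Gibbons,CS}. Related results, including positivity of the mass in the presence of suitable inner boundaries or ends, can be found in \cite{LN,CGNP,GT}. Alaee, Hung, and Khuri \cite{AHK} obtained a Penrose-type inequality in dimension $3$, with a constant that depends on the metric. These results do not cover black holes inside the AdS soliton. There the comparison with the Kottler metrics is false, since the mass can be negative.

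In this paper, we find the Penrose inequality that refines the Horowitz-Myers inequality. We keep the topological hypothesis of \cite{BH1,BH2} and allow an inner boundary, which may have any number of components.

\begin{definition}
\label{def.exterior}
Let $\theta_0,\hdots,\theta_{n-2}$ be the angular coordinates on $T^{n-1} = (\mathbb{R}/2\pi\mathbb{Z})^{n-1}$, let $\gamma$ be a metric on $T^{n-1}$ with constant coefficients, and put $\bar{g} = r^{-2} \, dr^2 + r^2 \gamma$. An \emph{exterior} is a complete, connected, orientable Riemannian manifold $(M,g)$ of dimension $n$, with compact non-empty boundary $\Gamma$, such that:
\begin{itemize}
\item The complement of a bounded open neighborhood of $\Gamma$ is diffeomorphic to $[r_0,\infty) \times T^{n-1}$.
\item The circle-valued functions $\theta_1,\hdots,\theta_{n-2}$ extend smoothly to $M$.
\item We have $|\bar{D}^i(g-\bar{g})|_{\bar{g}} = O(r^{-n})$ for all $i \geq 0$, and $|g-\bar{g}-r^{2-n} Q|_{\bar{g}} = o(r^{-n})$ for a smooth symmetric $(0,2)$-tensor $Q$ on $T^{n-1}$.
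\item The scalar curvature is at least $-n(n-1)$.
\item The mean curvature of $\Gamma$, with respect to the normal pointing out of $M$, is nonnegative. For example, $\Gamma$ may be minimal.
\end{itemize}
We write $|T|$ for the volume of $(T^{n-1},\gamma)$ and $\sigma$ for the length of its $\theta_0$-circles. The \emph{mass} is
\[m = \int_{T^{n-1}} n \tr_\gamma(Q) \, d\mathrm{vol}_\gamma.\]
The \emph{enclosing area} $A$ is the infimum of the areas of closed hypersurfaces that separate $\Gamma$ from infinity.
\end{definition}

If $\Gamma$ is an outermost minimal hypersurface, then $A$ is its total area. The mass of the AdS soliton in which the $\theta_0$-circle is contractible is
\[m_{\mathrm{HM}} = -r_*^n \, |T|, \qquad r_* = \frac{4\pi}{n\sigma}.\]

\begin{theorem}
\label{main.theorem}
Let $(M,g)$ be an exterior of dimension $3 \leq n \leq 7$. Then
\begin{equation}
\label{main.inequality}
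m - m_{\mathrm{HM}} \geq \frac{4\pi}{\sigma} \, A.
\end{equation}
More generally, for every $\kappa \geq \frac{2\pi}{\sigma}$ we have
\begin{equation}
\label{family}
m + \Big( \frac{2\kappa}{n} \Big)^n \, |T| \geq 2\kappa A.
\end{equation}
\end{theorem}

The best choice is $\kappa = \frac{n}{2} \max\{r_*,(A/|T|)^{\frac{1}{n-1}}\}$, and it gives the following bound.

\begin{corollary}
\label{profile}
Under the same hypotheses, $m/|T| \geq \mathcal{M}(A/|T|)$, where
\[\mathcal{M}(a) = \begin{cases} n r_* a - r_*^n & \text{if $a \leq r_*^{n-1}$,} \\ (n-1) \, a^{\frac{n}{n-1}} & \text{if $a \geq r_*^{n-1}$.} \end{cases}\]
\end{corollary}

The function $\mathcal{M}$ cannot be increased at any point. In particular, the constant $4\pi$ in (\ref{main.inequality}) is optimal.

\begin{theorem}
\label{sharpness}
Let $3 \leq n \leq 7$ and $\sigma,a > 0$. There is a sequence of exteriors with minimal boundary, in each of which the $\theta_0$-circle has length $\sigma$ and is contractible, such that $A/|T| \to a$ and $m/|T| \to \mathcal{M}(a)$.
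\end{theorem}

The second branch of $\mathcal{M}$ is the mass of the Kottler metrics. Thus the comparison with these metrics holds for $A/|T| \geq r_*^{n-1}$, whatever the topology of the horizon, and this threshold is exact.

\begin{remark}
In dimension $3$, the hypothesis on $\theta_1$ holds in suitable coordinates whenever some essential loop at infinity is contractible in $M$. Indeed, the loop theorem provides a compressing disk. We take its boundary as the $\theta_0$-circle, and the cohomology class dual to the disk extends that of $\theta_1$.
\end{remark}

In terms of the energy $E = m/16\pi$ and the entropy $S = A/4$, inequality (\ref{main.inequality}) reads $S \leq \sigma \, (E-E_{\mathrm{HM}})$. Here $1/\sigma$ is the temperature of the phase transition between the soliton and the Kottler black hole \cite{SSW}. The linear branch of $\mathcal{M}$ describes the coexistence of the two phases, as in the plasma balls of \cite{AMW}, which motivate our examples. The same bound on the density of states arises for holographic field theories on a torus \cite{Belin}. Theorem \ref{main.theorem} is therefore the statement to which the holographic argument of Engelhardt and Horowitz \cite{EH} leads in this setting. We treat only Riemannian data, and we do not classify the case of equality.

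The proof is guided by the Euclidean approach to black hole thermodynamics of Gibbons and Hawking \cite{GH}. We add a circle of imaginary time, and then we remove one of the original flat directions. The argument is organized as follows.

In Section \ref{preliminaries}, we fix notation and recall the slicing formula of Schoen and Yau and the two-dimensional inequality of Brendle and Hung.

In Section \ref{systolic}, we prove a systolic inequality for warped products $Y \times S^1$ in which two different circles are allowed to close up, namely the $\theta_0$-circle and the fiber.

In Section \ref{weight}, we construct the length $\rho$ of the time circle on a domain in the double of $M$. It approximately solves the Bernoulli problem $\Delta \rho = n\rho$, with $\rho=0$ and $|\nabla \rho| = \kappa$ on a free boundary. The free boundary is in general not the horizon. However, it separates the two ends of the double, so the flux of $\rho$ is at least $\kappa A$. This is the only place where the area enters.

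In Section \ref{slice}, we solve a weighted Plateau problem for each value of $\theta_{n-2}$. A bisection argument selects one solution, with a positive Jacobi field, that carries at least its share of the mass and the flux.

In Section \ref{proof.main}, we make a conformal change on this hypersurface and apply the systolic inequality, which proves Theorem \ref{main.theorem}. Section \ref{proof.sharpness} contains the proof of Theorem \ref{sharpness}.

\section{Notation and known results}
\label{preliminaries}

The mean curvature of a boundary is always taken with respect to the outward normal, and is positive for a Euclidean ball. We write $O_\infty(r^{-q})$ for a tensor which is $O(r^{-q})$ together with each of its covariant derivatives, measured in the hyperbolic background metric.

\begin{definition}
Let $(Y,g)$ be a Riemannian manifold with a positive function $\rho$, and let $\Sigma$ be a hypersurface with unit normal $\nu$. We set
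\begin{gather*}
R_{Y,\rho} = R_Y - 2\rho^{-1} \Delta \rho, \qquad \Delta_\rho f = \rho^{-1} \Div(\rho \nabla f), \\
H_{\Sigma,\rho} = H_\Sigma + \partial_\nu \log \rho.
\end{gather*}
We call $\Sigma$ \emph{$\rho$-stationary} if $H_{\Sigma,\rho}=0$.
\end{definition}

These are the scalar curvature, the Laplacian, and the mean curvature of $\Sigma \times S^1$ in the warped product $(Y \times S^1,g+\rho^2 dt^2)$. Suppose that $\dim Y = n-1$, and put $\tilde{g} = U^2 g$ and $\tilde{\rho} = U\rho$ for a positive function $U$. The usual formulas for a conformal change in dimension $n$ give
\begin{align}
\label{conformal.R}
U^{n+1} \tilde{R}_{Y,\tilde{\rho}} &= U^{n-1} R_{Y,\rho} - 2\Delta_\rho(U^{n-1}) + n(n-1) \, U^{n-3} |\nabla U|^2, \\
\label{conformal.H}
U \tilde{H}_{\Sigma,\tilde{\rho}} &= H_{\Sigma,\rho} + (n-1) \, \partial_\nu \log U.
\end{align}

For a function $\varphi$ on a Riemannian manifold $\Sigma$, put
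\[\mathcal{S}(\Sigma,\varphi) = R_\Sigma - 2\Delta_\Sigma \varphi - |\nabla^\Sigma \varphi|^2.\]
The next lemma is the free boundary form of the slicing formula of \cite{SY,GL}; see \cite{BH1}, Section 4.

\begin{lemma}
\label{slicing}
Let $\Sigma$ be compact, with outward normal $\eta$ along $\partial\Sigma$. Let $\Sigma' \subset \Sigma$ be a compact, connected, two-sided free boundary hypersurface which is stationary and stable for the functional $\int e^\varphi$. Let $e^\psi$ be a first eigenfunction of its stability form. Then
\[\mathcal{S}(\Sigma',\varphi+\psi) \geq \mathcal{S}(\Sigma,\varphi) + |\nabla^{\Sigma'} \psi|^2\]
on $\Sigma'$, and $H_{\partial\Sigma'} + \partial_\eta(\varphi+\psi) = H_{\partial\Sigma} + \partial_\eta \varphi$ on $\partial\Sigma'$.
\end{lemma}

\begin{theorem}[Brendle and Hung \cite{BH1}, Theorem 1.1]
\label{2D}
Let $n>2$, and let $\Sigma$ be a compact, connected, orientable surface with non-empty boundary. Suppose that
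\[\mathcal{S}(\Sigma,\varphi) \geq -n(n-1) + \frac{1}{n-2} \, |\nabla \varphi|^2,\]
and put $h = \inf_{\partial\Sigma} (H_{\partial\Sigma} + \partial_\eta\varphi) - (n-1)$. If $\partial\Sigma$ is connected, then $2h \, |\partial\Sigma|^n < (4\pi/n)^n$. Otherwise $h \leq 0$.
\end{theorem}

We also use the regularity and compactness theory for area-minimizing hypersurfaces in manifolds of dimension at most $7$. See \cite{Simon} for the interior theory, \cite{Allard} for a prescribed boundary, and \cite{Gruter,GJ} for a free boundary. Weighted area is the area of a conformal metric, so the theory applies to it. No convexity is needed along a free boundary, because area lying in the supporting hypersurface is not counted.

\section{A systolic inequality for manifolds with an inner boundary}
\label{systolic}

\begin{proposition}
\label{systolic.inequality}
Let $3 \leq n \leq 7$ and $\kappa,k>0$. Let $Y$ be a compact, connected, orientable Riemannian manifold of dimension $n-1$ with a positive smooth function $\rho$. Suppose that $\partial Y$ is the disjoint union of closed hypersurfaces $\partial_+ Y$ and $\partial_- Y$, where $\partial_- Y$ may be empty, and that the following conditions hold:
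\begin{itemize}
\item There is a smooth homotopy equivalence $(\theta_0,\hdots,\theta_{n-3}): \partial_+ Y \to T^{n-2}$, and $\theta_1,\hdots,\theta_{n-3}$ extend to $Y$.
\item $R_{Y,\rho} \geq -n(n-1)$.
\item $\rho \, H_{\partial Y,\rho} \geq -\kappa$ on $\partial_- Y$, and $\rho \geq \kappa/k$ on $\partial_+ Y$.
\item Each closed curve in $\partial_+ Y$ that is homologous to a non-zero multiple of the $\theta_0$-circle has length at least $2\pi/k$.
\end{itemize}
Then
\[\inf_{\partial_+ Y} H_{\partial Y,\rho} \leq n-1 + \frac{1}{2} \Big( \frac{2k}{n} \Big)^n.\]
\end{proposition}

\textbf{Proof.}
Put $\varphi = \log \rho$, so that $\mathcal{S}(Y,\varphi) = R_{Y,\rho} + |\nabla \varphi|^2$. We construct connected, oriented submanifolds $Y = \Sigma_{n-1} \supset \hdots \supset \Sigma_2$, with $\dim \Sigma_d = d$ and
\begin{equation}
\label{degree}
\int_{\Sigma_d \cap \partial_+ Y} d\theta_0 \wedge \hdots \wedge d\theta_{d-2} \neq 0,
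\end{equation}
and functions $\psi_d$ on $\Sigma_d$ for $d \leq n-2$. Write $\varphi_d = \varphi + \psi_d + \hdots + \psi_{n-2}$. Given $\Sigma_d$ with $d \geq 3$, minimize $\int e^{\varphi_d}$ in the class in $H_{d-1}(\Sigma_d,\partial\Sigma_d;\mathbb{Z})$ of a regular level set of $\theta_{d-2}$. The minimizer is smooth, and one of its components satisfies (\ref{degree}) with $d-1$ in place of $d$. Call this component $\Sigma_{d-1}$, and let $\psi_{d-1}$ be given by Lemma \ref{slicing}. By induction,
\begin{align}
\label{sliced.interior}
\mathcal{S}(\Sigma_d,\varphi_d) &\geq -n(n-1) + |\nabla^{\Sigma_d} \varphi|^2 + \sum_{i=d}^{n-2} |\nabla^{\Sigma_d} \psi_i|^2, \\
\label{sliced.boundary}
H_{\partial\Sigma_d} + \partial_\eta \varphi_d &= H_{\partial Y,\rho}.
\end{align}

\textit{Case 1:} The surface $\Sigma_2$ is disjoint from $\partial_- Y$. The function $\varphi_2$ is a sum of $n-2$ terms. By (\ref{sliced.interior}) and the Cauchy-Schwarz inequality, Theorem \ref{2D} applies to $(\Sigma_2,\varphi_2)$. If $\partial\Sigma_2$ is disconnected, we are done by (\ref{sliced.boundary}). If it is connected, then $d\theta_1,\hdots,d\theta_{n-3}$ integrate to zero over it by Stokes' theorem, while $d\theta_0$ does not. Hence $|\partial\Sigma_2| \geq 2\pi/k$, and Theorem \ref{2D} again gives the claim.

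\textit{Case 2:} The surface $\Sigma_2$ meets $\partial_- Y$. Let $\Sigma_1$ minimize $\int e^{\varphi_2}$ among curves in $\Sigma_2$ from $\partial_- Y$ to $\partial_+ Y$. This curve touches the boundary only at its endpoints, so Lemma \ref{slicing} gives (\ref{sliced.interior}) and (\ref{sliced.boundary}) for $d=1$. Parametrize $\Sigma_1$ by arclength $s \in [0,l]$, starting on $\partial_- Y$, and put $p = \varphi_1'$ and $y = \varphi'$. Then
\begin{equation}
\label{ode}
2p' + p^2 + y^2 + \frac{(p-y)^2}{n-2} \leq n(n-1).
\end{equation}
Moreover, $\rho(0) \, p(0) \leq \kappa$ and $p(l) \geq \inf_{\partial_+ Y} H_{\partial Y,\rho}$.

We use the comparison functions of \cite{BH1},
\[F(s) = \tanh \frac{ns}{2}, \qquad G(s) = \Big( \cosh \frac{ns}{2} \Big)^{\frac{2(n-1)}{n}}.\]
They satisfy $F' = \frac{n}{2}(1-F^2)$ and $G' = (n-1)FG$. Using (\ref{ode}) and $\rho' = y\rho$, we find
\[\big[ G\rho \, (p-(n-1)F) \big]' \leq -\frac{n-1}{2(n-2)} \, G\rho \, \big( p-y-(n-2)F \big)^2 \leq 0.\]
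Since $\rho(l) \geq \kappa/k$, it follows that $p(l) \leq (n-1)F(l) + k/G(l)$. Put $X = G(l)^{-\frac{1}{n-1}}$. Then $F(l) = (1-X^n)^{\frac{1}{2}} \leq 1 - \frac{1}{2} X^n$, and therefore
\[p(l) - (n-1) \leq k X^{n-1} - \frac{n-1}{2} X^n \leq \frac{1}{2} \Big( \frac{2k}{n} \Big)^n.\]
This proves the claim in the second case. \qed

\section{Construction of the weight function}
\label{weight}

In Sections \ref{weight}--\ref{proof.main}, we fix an exterior $(M,g)$ of dimension $3 \leq n \leq 7$ and a number $\kappa \geq 2\pi/\sigma$. We put
\[q = n - \tfrac{1}{4}.\]
Let $L$ be a large radius. The constants $C,c,r_1,r_2,\hdots$, and those implicit in $O(\cdot)$, do not depend on $L$ or on the parameter $\varepsilon$ below. A constant $C_L$ may depend on $L$, but not on $\varepsilon$. The symbol $o(1)$ refers to the limit $L \to \infty$.

Let $\hat{M}$ be the double of $M \setminus \{r>L\}$ along $\Gamma$. Its boundary consists of $\partial_+ \hat{M} = \{r=L\}$ and the mirror image $\partial_- \hat{M}$. Unless we say otherwise, the coordinate $r$ refers to the first copy. The maps $\theta_1,\hdots,\theta_{n-2}$ extend to $\hat{M}$.

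Because $\Gamma$ has nonnegative mean curvature, the doubled metric satisfies Miao's corner condition. By \cite{Miao}, Section 3, it is a uniform limit of smooth metrics that agree with it outside shrinking neighborhoods of $\Gamma$ and have a common lower bound on scalar curvature. For each $L$ we fix one of these metrics and denote it again by $g$. Let $R$ be its scalar curvature, and put
\[\omega = n \, \max \Big\{ 1,\frac{2n-R}{n(n+1)} \Big\}^{\frac{n+1}{2}}.\]
Thus $\omega=n$ wherever $R \geq -n(n-1)$. Minimizing over $U$ shows that
\begin{equation}
\label{omega}
n(n-1) \, U^{n+1} + (R-2n) \, U^{n-1} \geq -2\omega \quad \text{for all $U>0$.}
\end{equation}
We choose the approximation so close that
\begin{equation}
\label{smoothing}
\int_{\hat{M}} (\omega-n) \leq L^{-2} \qquad \text{and} \qquad \int_{\hat{M}} |\nabla \phi| \geq A - L^{-1}
\end{equation}
for every Lipschitz function $\phi$ with $\phi=0$ on $\partial_+ \hat{M}$ and $\phi=1$ on $\partial_- \hat{M}$. To see that the second condition can be met, let $\iota$ be the reflection. On the first copy, $\phi + 1 - \phi \circ \iota$ equals $1$ on $\Gamma$ and $0$ on $\{r=L\}$. So the coarea formula gives $\int_{\hat{M}} |\nabla \phi| \geq A$ for the unsmoothed metric.

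We replace the Bernoulli problem \cite{AC} by a semilinear approximation, as in \cite{BCN}. For small $\varepsilon>0$, choose a smooth function $b: \mathbb{R} \to [0,\infty)$ such that:
\begin{itemize}
\item $b=0$ on $(-\infty,0] \cup [\varepsilon,2\varepsilon]$, and $\int_0^\varepsilon b = \frac{1}{2}\kappa^2$.
\item $n(s-3\varepsilon) \leq b(s) \leq n(s-2\varepsilon)$ for $s \geq 2\varepsilon$.
\item $b(s) = n(s-3\varepsilon)$ for $s \geq 4\varepsilon$.
\end{itemize}
Put $B(s) = \int_0^s b$. Let $v$ minimize
\[\mathcal{E}(v) = \int_{\hat{M}} \Big( \frac{1}{2} |\nabla v|^2 + B(v) \Big)\]
subject to $v=L$ on $\partial_+ \hat{M}$ and $v=0$ on $\partial_- \hat{M}$. Then $v$ is smooth, $0 \leq v \leq L$, and $\Delta v = b(v)$.

\begin{lemma}
\label{v.barriers}
We have $|v-r| \leq C r^{1-q} + 3\varepsilon$ on $\{r_1 \leq r \leq L\}$, and $|\nabla v| \leq C L^{-1}$ on $\partial_- \hat{M}$.
\end{lemma}

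\textbf{Proof.}
We use the identity $\Delta r^a = a(a+n-1) \, r^a + O(r^{a-n})$ and take $r_1$ large. Define
\begin{equation}
\label{V}
V = r + \frac{r_1^q}{q-1} \, r^{1-q} \quad \text{for $r \geq r_1$,}
\end{equation}
and extend $V$ as a constant to the rest of $\hat{M}$. This function is of class $C^{1,1}$ and satisfies $\Delta V \leq nV$. Since $\Delta v \geq n(v-3\varepsilon)$, we get $v \leq V+3\varepsilon$.

In particular, $v \leq C$ on the second copy. There $v$ is subharmonic and $r^{-1}$ is superharmonic for $r \geq r_1$, so $0 \leq v \leq C(r^{-1}-L^{-1})$. This bounds the gradient on $\partial_- \hat{M}$.

For the lower bound, define $\Phi: \mathbb{R} \to \mathbb{R}$ by
\[\Phi' = \Big( \frac{1}{2} + \kappa^{-2} B(\min\{\Phi,\varepsilon\}) \Big)^{\frac{1}{2}}, \qquad \Phi(\varepsilon) = \varepsilon.\]
Then $2^{-\frac{1}{2}} \leq \Phi' \leq 1$ and $\Phi(s) \geq s$, with equality for $s \geq \varepsilon$. For $s \leq \varepsilon$ we have $\Phi'' = b(\Phi)/(2\kappa^2)$. For $a \geq 2r_1$, the function $w_a = r - a^q r^{1-q}$ satisfies $\Delta w_a > nr$ and $|\nabla w_a| \geq 2\kappa$ on $\{r \geq r_1\}$. Considering the sets $\{w_a \leq \varepsilon\}$ and $\{w_a > \varepsilon\}$ separately, we obtain
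\[\Delta \Phi(w_a) > b(\Phi(w_a)).\]
The inequality $\Phi(w_a) < v$ holds on $\{r=r_1\}$ and $\{r=L\}$ for all $a \geq 2r_1$, and it holds on the whole region between them if $a$ is very large. As $a$ decreases, a first interior contact point is excluded by the strict differential inequality. Hence $v \geq \Phi(w_{2r_1}) \geq r - C r^{1-q}$. \qed \\

The next estimate is proved by Modica's method \cite{Modica}.

\begin{lemma}
\label{v.gradient}
We have $|\nabla v|^2 \leq 2B(v) + C_L \, v + C L^{-2}$.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{v.barriers}, the equation for $v$ is linear on $\{r \geq L/2\}$. Hence $|\nabla v| \leq C_L$ on $\partial_+ \hat{M}$. Choose $K \geq 0$ with $\Ric \geq -Kg$, and put
\[\Psi(s) = 2B(s) + \Lambda s - (K+1)s^2.\]
We fix $\Lambda$, independently of $\varepsilon$, so large that $\Psi' \geq 2b$ on $[0,L]$ and $|\nabla v|^2 \leq \Psi(L)$ on $\partial_+ \hat{M}$.

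Suppose that $|\nabla v|^2 - \Psi(v)$ has a positive interior maximum. At that point $\nabla v$ is a non-zero eigenvector of $D^2 v$ with eigenvalue $\frac{1}{2}\Psi'$. Bochner's formula gives
\begin{align*}
0 &\geq 2|D^2 v|^2 + (2b'-2K-\Psi'') \, |\nabla v|^2 - \Psi' b \\
&\geq \tfrac{1}{2} \Psi' \, (\Psi'-2b) + 2|\nabla v|^2 > 0,
\end{align*}
which is absurd. Thus $|\nabla v|^2 - \Psi(v) \leq \sup_{\partial_- \hat{M}} |\nabla v|^2 \leq CL^{-2}$. \qed

\begin{lemma}
\label{v.flux}
We have
\[\int_{\partial_+ \hat{M}} \partial_\eta v - n \int_{\hat{M}} v \geq \kappa \, (A-L^{-1}) - C_L \, \varepsilon^{\frac{1}{2}}.\]
\end{lemma}

\textbf{Proof.}
Put $t = \varepsilon^{\frac{1}{2}}$ and $v_t = \max\{v-t,0\}$. On $\{\varepsilon < v < t\}$ we have $\frac{1}{2}|\nabla v|^2 + B(v) \geq \kappa |\nabla v|$. By (\ref{smoothing}), the integral of $|\nabla v|$ over this set is at least $(t-\varepsilon)(A-L^{-1})$. On $\{v>t\}$ we have $B(v)-B(v-t) \geq nt(v-t-3\varepsilon)$. Therefore
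\[\mathcal{E}(v) - \mathcal{E}(v_t) \geq \kappa t \, (A-L^{-1}) + nt \int_{\hat{M}} v - C_L t^2.\]
Let $\chi$ be a cutoff function with values in $[0,1]$ which equals $1$ on $\partial_+ \hat{M}$ and is supported in $\{r \geq L/2\}$. On this region $v \geq 1$ and $\Delta v = n(v-3\varepsilon)$. Hence
\begin{align*}
\mathcal{E}(v_t+t\chi) - \mathcal{E}(v_t) &\leq t \int_{\hat{M}} \big( \langle \nabla v,\nabla \chi \rangle + nv\chi \big) + C_L t^2 \\
&\leq t \int_{\partial_+ \hat{M}} \partial_\eta v + C_L t^2.
\end{align*}
The function $v_t+t\chi$ has the same boundary values as $v$, so $\mathcal{E}(v) \leq \mathcal{E}(v_t+t\chi)$. Dividing by $t$ gives the result. \qed

\begin{proposition}
\label{existence.of.rho}
For large $L$, there are a compact, connected, smooth domain $\Omega \subset \hat{M}$ containing $\{r_2 \leq r \leq L\}$, a positive smooth function $\rho$ on $\Omega$, and a number $\kappa_L = \kappa+o(1)$ with the following properties. Here $\partial_+ \Omega = \{r=L\}$ and $\partial_- \Omega = \partial\Omega \setminus \partial_+ \Omega$.
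\begin{itemize}
\item[(i)] $R_{\Omega,\rho} \geq R-2n$.
\item[(ii)] $\rho \, H_{\partial\Omega,\rho} \geq -\kappa_L$ on $\partial_- \Omega$.
\item[(iii)] $\log \rho = \log r + O_\infty(r^{-q})$ on $\{r_2 \leq r \leq L\}$.
\item[(iv)] The quantity
\[\mathcal{I} = \int_{\partial_+ \Omega} \rho \, \big( H_{\partial\Omega,\rho}-(n-1) \big) - \int_\Omega \omega\rho\]
satisfies $\mathcal{I} \geq \kappa A - \frac{1}{2} m - o(1)$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Choose $\varepsilon \leq L^{-n}$ so small that $C_L \, \varepsilon^{\frac{1}{2}} \leq L^{-1}$ for the constants in Lemmas \ref{v.gradient} and \ref{v.flux}. Let $s_0 \in (\varepsilon,2\varepsilon)$ be a regular value of $v$, and let $s_1$ be slightly larger than $s_0$. Let $\Omega$ be the component of $\{v \geq s_1\}$ that contains $\partial_+ \hat{M}$, and put $\rho = v-s_0$.

On $\Omega$ we have $\Delta \rho = b(v) \leq n\rho$, which is (i). On $\partial_- \Omega$ we have
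\[\rho \, H_{\partial\Omega,\rho} = (s_1-s_0) \, H_{\partial\Omega} - |\nabla v|.\]
Here $|\nabla v| \leq \kappa+o(1)$ by Lemma \ref{v.gradient}, and $H_{\partial\Omega}$ stays bounded as $s_1 \searrow s_0$. So (ii) holds if $s_1$ is close enough to $s_0$. For $r \geq r_2/2$ we have $(\Delta-n)(v-3\varepsilon-r) = O_\infty(r^{1-n})$. Hence (iii) follows from Lemma \ref{v.barriers} and Schauder estimates.

By interpolation, the first derivatives of $g-\bar{g}-r^{2-n}Q$ are $o(r^{-n})$. Therefore
\[H_{\partial\Omega} = n-1-\frac{n}{2} \, L^{-n} \tr_\gamma(Q) + o(L^{-n})\]
on $\partial_+ \Omega$, and $\int_{\partial_+ \Omega} \rho \, (H_{\partial\Omega}-(n-1)) = -\frac{1}{2} m+o(1)$. By (\ref{smoothing}), $\int_\Omega \omega\rho \leq n\int_{\hat{M}} v + L^{-1}$. Now (iv) follows from Lemma \ref{v.flux}. \qed

\section{Existence of a $\rho$-stationary hypersurface with a positive Jacobi field}
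\label{slice}

Let $\tilde{\Omega}$ be the infinite cyclic cover of $\Omega$ determined by $\theta_{n-2}$. It is connected and has two ends. Let $x: \tilde{\Omega} \to \mathbb{R}$ be a lift of $\theta_{n-2}$, scaled so that $|dx|_\gamma=1$. The corresponding cover of $(T^{n-1},\gamma)$ is a product $(T' \times \mathbb{R},\gamma'+dx^2)$, where $T'$ is a flat torus of dimension $n-2$. A generator $\mathcal{T}$ of the deck group increases $x$ by $P = |T|/|T'|$. We put $S_t = \{r=L, \, x=t\}$.

\begin{definition}
A set $E \subset \tilde{\Omega}$ is a \emph{$t$-minimizer} if it minimizes
\[\mathcal{P}_t(E) = \int_{\partial E} \rho + \int_{\partial_+ \tilde{\Omega}} \rho \, |1_E-1_{\{x<t\}}|\]
among all sets of locally finite perimeter. The first term is the weighted perimeter in the interior of $\tilde{\Omega}$, and the second involves the trace of $1_E$.
\end{definition}

Minimizers exist by compactness and lower semicontinuity. We write $\partial E$ for the closure of the interior boundary. Since $H_{\partial\Omega,\rho} = n+o(1)$ is positive on $\partial_+ \Omega$, the maximum principle shows that a $t$-minimizer has trace $1_{\{x<t\}}$, and that $\partial E$ meets $\partial_+ \tilde{\Omega}$ exactly in $S_t$. Away from $S_t$, the hypersurface $\partial E$ is smooth, embedded, and $\rho$-stationary, and it meets $\partial_- \tilde{\Omega}$ orthogonally. It is compact, because it has finite area and satisfies a uniform lower density bound. Each end of $\tilde{\Omega}$ contains an end of $\partial_+ \tilde{\Omega}$, so $E$ coincides with $\{x<t\}$ outside a compact set.

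For $s \leq t$ we have $\mathcal{P}_s(E \cap E') + \mathcal{P}_t(E \cup E') \leq \mathcal{P}_s(E) + \mathcal{P}_t(E')$. Consequently, if $E$ is an $s$-minimizer and $E'$ is a $t$-minimizer, then
\begin{equation}
\label{lattice}
\text{$E \cap E'$ is an $s$-minimizer and $E \cup E'$ is a $t$-minimizer.}
\end{equation}

\begin{lemma}
\label{graph}
If $E$ is a $t$-minimizer, then $\partial E \cap \{r_3 \leq r \leq L\}$ is a smooth graph over $[r_3,L] \times T'$ of the form $x = t+O_\infty(r^{-q-1})$.
\end{lemma}

\textbf{Proof.}
We use sliding barriers, in the spirit of \cite{BH2}. Put $z=r^{-1}$, so that $\bar{g} = z^{-2}(dz^2+dx^2+\gamma')$. For the metric $\bar{g}$ and the weight $r$, the weighted mean curvature of a hypersurface is $zH_0 - n\nu_z$. Here $H_0$ and $\nu$ are the Euclidean mean curvature and unit normal.

Fix $x_0 \in \mathbb{R}$. For $a>0$, let $D_a = \{\phi<1\}$, where
\[\phi = \Big( \frac{16z}{a} \Big)^{q+1} + \Big( \frac{x-x_0}{a} \Big)^2.\]
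On $\partial D_a$, the Euclidean gradient satisfies $a^{-1} \leq |\nabla\phi| \leq Ca^{-1}$, and so $\nu_z \geq c \, (z/a)^q$. Since $z\phi_{zz} = q\phi_z$ and $z \leq a/16$, we obtain
\[0 \leq zH_0 = z \, \frac{\phi_{zz}\nu_x^2 + \phi_{xx}\nu_z^2}{|\nabla\phi|} \leq \Big( q+\frac{1}{8} \Big) \nu_z = \Big( n-\frac{1}{8} \Big) \nu_z.\]
In particular, $\partial D_a$ has bounded second fundamental form with respect to $\bar{g}$. Passing to the metric $g$ and the weight $\rho$, we find
\[H_{\partial D_a,\rho} \leq -c \, (z/a)^q + Cz^q < 0\]
for all $a \leq a_0$, where $a_0$ is a small constant independent of $L$.

Suppose that $|x_0-t|>a_0$. The closures of the sets $D_a$, $a \leq a_0$, miss $S_t$. These sets increase with $a$, and they miss $\tilde{\Omega}$ when $a$ is very small. By the maximum principle, $D_{a_0}$ is disjoint from $\partial E$. In view of the trace of $E$, the set $D_{a_0} \cap \tilde{\Omega}$ lies in $E$ if $x_0<t$, and in the complement of $E$ if $x_0>t$. Thus, for $z<a_0/16$, the sets $E$ and $\{x<t\}$ can differ only where $|x-t| \leq Cz^{q+1}$.

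This is a slab of width $O(r^{-q})$ with respect to $g$. For $r$ large, the compactness theorem for minimizers and Allard's interior and boundary regularity theorems show that $\partial E$ is a single graph, with small $C^{1,\frac{1}{2}}$-norm on unit balls. The hypersurface $\{x=t\}$ has weighted mean curvature $O_\infty(r^{-q})$ and has the same boundary $S_t$. Schauder estimates now give the stated bounds. \qed \\

Let $\eta$ be the outward normal of $\partial_+ \tilde{\Omega}$. Let $\xi$ be the unit normal of $S_t$ in $\partial_+ \tilde{\Omega}$ pointing towards larger $x$, and put $\lambda = 1/dx(\xi)$. For a $t$-minimizer $E$, we write the outward conormal of $\partial E$ and the outward normal of $E$ along $S_t$ as
\begin{equation}
\label{angle}
\mu = \cos\alpha \, \eta + \sin\alpha \, \xi, \qquad \nu = \cos\alpha \, \xi - \sin\alpha \, \eta.
\end{equation}
Let $H_S$ be the mean curvature of $S_t$ in $\partial_+ \tilde{\Omega}$. Then
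\begin{equation}
\label{sizes}
\alpha = O(L^{-q}), \qquad \lambda = L \, (1+O(L^{-n})), \qquad H_S = O(L^{-n}).
\end{equation}

\begin{proposition}
\label{good.slice}
There are a number $t$, a $t$-minimizer $E$, and a positive smooth function $f$ on the component $Y$ of $\partial E$ containing $S_t$, such that:
\begin{itemize}
\item[(i)] $R_{Y,\rho} - 2f^{-1}\Delta_\rho f \geq R-2n$ on $Y$.
\item[(ii)] $\rho \, (H_{\partial Y,\rho} + \partial_\mu \log f) \geq -\kappa_L$ on $\partial_- Y = Y \cap \partial_- \tilde{\Omega}$, where $\mu$ is the outward conormal.
\item[(iii)] $f = \lambda\cos\alpha$ on $S_t$, and
\[\int_{S_t} \rho \, \big( fH_{\partial Y,\rho} + \partial_\mu f - (n-1)f \big) - \int_Y \omega\rho f \geq \frac{\mathcal{I}}{P} - o(1).\]
\end{itemize}
\end{proposition}

\textbf{Proof.}
The radius $L$ is fixed until the last step.

\textit{Step 1: Choice of $t$ and $E$.} Let $E'$ be any $0$-minimizer. We have $E' \subset \mathcal{T}^j E'$ for large $j$, so $E_0 = \bigcap_{j \geq 0} \mathcal{T}^j E'$ is a finite intersection. It is a $0$-minimizer by (\ref{lattice}). Moreover, $E_0 \subset \mathcal{T}E_0$, and $\mathcal{T}E_0 \setminus E_0$ is a bounded fundamental domain. For a $t$-minimizer $E \supset E_0$, put
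\[\Theta(t,E) = \int_0^t \int_{S_s} \lambda\rho \, \big( H_{\partial\Omega,\rho}-(n-1) \big) \, ds + \int_{S_t} \rho\alpha - \int_{E \setminus E_0} \omega\rho.\]
Then $\Theta(P,\mathcal{T}E_0) - \Theta(0,E_0) = \mathcal{I}$.

Given nested minimizers for the endpoints of an interval, (\ref{lattice}) provides a minimizer for the midpoint that lies between them. We bisect $[0,P]$ repeatedly, each time keeping a half on which the increment of $\Theta$ is largest. This gives nested intervals $[t_j^-,t_j^+]$ of length $d_j = 2^{-j}P$, and $t_j^\pm$-minimizers $E_j^- \subset E_j^+$, such that
\begin{equation}
\label{increment}
\Theta(t_j^+,E_j^+) - \Theta(t_j^-,E_j^-) \geq d_j \, \frac{\mathcal{I}}{P}.
\end{equation}
Let $t$ be the common point of the intervals. The sets $E_j^\pm$ converge monotonically to $t$-minimizers $E^- \subset E^+$. By the regularity theory and Lemma \ref{graph}, their boundaries converge smoothly and with multiplicity one, up to $\partial\tilde{\Omega}$. Hence $\Theta(t,E^+) \geq \Theta(t,E^-)$.

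On the other hand, the inclusion $E^- \subset E^+$ implies $\alpha^+ \leq \alpha^-$ on $S_t$. Since $\omega\rho>0$, the set $E^+ \setminus E^-$ must have measure zero. We put $E = E^- = E^+$.

\textit{Step 2: Construction of $f$.} Choose a vector field $W$ near $Y$ which is tangent to $\partial\tilde{\Omega}$, equals $\lambda\xi$ on $\partial_+ \tilde{\Omega}$, and satisfies $\langle W,\nu \rangle>0$ on $Y$. Near $Y$, write $\partial E_j^\pm$ as graphs of functions $w_j^\pm$ along the flow of $W$. The difference $w_j^+-w_j^-$ is nonnegative and equals $d_j$ on $S_t$. It solves a linear elliptic equation, with a homogeneous oblique boundary condition on $\partial_- Y$. The coefficients converge smoothly to those of the linearized free boundary problem at $Y$.

Let $c_j = \max (w_j^+-w_j^-) \geq d_j$. By Schauder estimates, a subsequence of $c_j^{-1}(w_j^+-w_j^-)$ converges smoothly to a function $w \geq 0$ with $\max w = 1$. On $S_t$, this function equals the constant $\tau = \lim d_j/c_j$. The function $f = w \, \langle W,\nu \rangle$ is a Jacobi field on the minimal hypersurface $Y \times S^1$ in the warped product $X = \tilde{\Omega} \times S^1$. That is,
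\[\Delta_\rho f + (\Ric_X(\nu,\nu) + |h|^2) f = 0 \quad \text{on $Y$,} \qquad \partial_\mu f = h_{\partial\Omega}(\nu,\nu) f \quad \text{on $\partial_- Y$,}\]
where $h$ and $h_{\partial\Omega}$ are the second fundamental forms of $Y \times S^1$ and $\partial\Omega$. The strong maximum principle and the Hopf lemma give $f>0$ on $Y \setminus S_t$. By the Gauss equation,
\[R_{Y,\rho} - 2f^{-1}\Delta_\rho f = R_{\Omega,\rho} + |h|^2.\]
On $\partial_- Y$ we have $H_{\partial Y,\rho} + \partial_\mu \log f = H_{\partial\Omega,\rho}$. So (i) and (ii) follow from Proposition \ref{existence.of.rho}, once we know that $\tau>0$.

\textit{Step 3: The integral inequality.} Let $\dot{\alpha}$ be the first variation of the angle $\alpha$ for the variation of $Y$ with velocity $wW$. The set $E_j^+ \setminus E_j^-$ contains the region between the two graphs. Dividing (\ref{increment}) by $c_j$ and letting $j \to \infty$, we therefore get
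\[\tau \int_{S_t} \lambda\rho \, \big( H_{\partial\Omega,\rho}-(n-1)+\alpha H_S \big) + \int_{S_t} \rho\dot{\alpha} - \int_Y \omega\rho f \geq \tau \, \frac{\mathcal{I}}{P}.\]
Here we used that $\rho$ is constant on $\partial_+ \Omega$. By Lemma \ref{boundary.identity}, this inequality can be written as
\begin{equation}
\label{limit}
\int_{S_t} \rho \, \big( fH_{\partial Y,\rho} + \partial_\mu f - \tau\lambda \, (n-1-\alpha H_S) \big) - \int_Y \omega\rho f \geq \tau \, \frac{\mathcal{I}}{P}.
\end{equation}
If $\tau=0$, then $f=0$ and $\partial_\mu f \leq 0$ on $S_t$. The left side of (\ref{limit}) is then negative and the right side is zero. So $\tau>0$, and after dividing $f$ by $\tau$ we may take $\tau=1$. Then $0 < f = \lambda\cos\alpha \leq \lambda$ on $S_t$. Finally, (\ref{sizes}) gives $\int_{S_t} \rho\lambda \, |\alpha H_S| = O(L^{-q})$, and (iii) follows. \qed

\section{Proof of Theorem \ref{main.theorem}}
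\label{proof.main}

Let $Y$ and $f$ be as in Proposition \ref{good.slice}. We use the graph in Lemma \ref{graph} to identify $Y \cap \{r \geq r_3\}$ with $[r_3,L] \times T'$. On this region,
\begin{equation}
\label{Y.asymptotics}
g|_Y = r^{-2} dr^2 + r^2\gamma' + O_\infty(r^{-q}), \qquad \log\rho = \log r + O_\infty(r^{-q}).
\end{equation}

\begin{lemma}
\label{yamabe}
There is a positive smooth function $U$ on $Y$, equal to $1$ on $S_t$, such that $\tilde{g} = U^2 g|_Y$ and $\tilde{\rho} = U\rho$ satisfy
\[\tilde{R}_{Y,\tilde{\rho}} = -n(n-1) \quad \text{on $Y$,} \qquad \tilde{\rho} \, \tilde{H}_{\partial Y,\tilde{\rho}} = -\kappa_L \quad \text{on $\partial_- Y$.}\]
Moreover, $U = 1+O_\infty(r^{-q})$ on $\{L/2 \leq r \leq L\}$.
\end{lemma}

\textbf{Proof.}
Minimize
\begin{align*}
&\int_Y \rho \, \Big( \frac{4(n-1)}{n-2} |\nabla u|^2 + R_{Y,\rho} \, u^2 + (n-1)(n-2) \, |u|^{\frac{2n}{n-2}} \Big) \\
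&\qquad + 2\int_{\partial_- Y} (\rho H_{\partial Y,\rho}+\kappa_L) \, u^2
\end{align*}
over all $u \in H^1(Y)$ with $u=1$ on $S_t$. The functional is coercive, by the trace inequality and the presence of the superquadratic term. So it has a nonnegative minimizer $u$. This is smooth, and it is positive by the strong maximum principle and the Hopf lemma. The Euler-Lagrange equations are the two stated identities for $U = u^{\frac{2}{n-2}}$.

By (\ref{Y.asymptotics}), the equation for $r \geq r_3$ has the form
\[\Delta_\rho u = N(u) + O_\infty(r^{-q}) \, u, \qquad N(u) = \frac{n(n-2)}{4} \, \big( u^{\frac{n+2}{n-2}}-u \big).\]
It obeys the comparison principle, because $N(u)/u$ is increasing. The function $N$ is convex, with $N(1)=0$ and $N'(1) = n > \frac{3}{4}q$. Furthermore,
\[\Delta_\rho r^{-q} = \big( \tfrac{3}{4}q+O(r^{-q}) \big) \, r^{-q}, \qquad \Delta_\rho r^{-1} = \big( 2-n+O(r^{-q}) \big) \, r^{-1}.\]

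Fix $r_4$ large. The interior estimate of Keller and Osserman \cite{Keller,Osserman} gives $u \leq C$ on $\{r=r_4\}$. For all large $K$, the function $1+Kr^{-q}$ is a supersolution on $\{r \geq r_4\}$. Hence $u \leq 1+Cr^{-q}$ there.

Next, $1-r_4/r$ is a subsolution on $\{r \geq r_4\}$, so $u \geq 1-r_4/r$. Choose $\delta>0$ small and then $r_5 \geq r_4/\delta$ large. The function $1-\delta \, (r_5/r)^q$ is a subsolution on $\{r_5 \leq r \leq L\}$, and it lies below $u$ on both boundary components. Hence $u \geq 1-Cr^{-q}$ there. Schauder estimates give the bounds on the derivatives. \qed

\begin{lemma}
\label{total.mean.curvature}
Put $\zeta = \tilde{H}_{\partial Y,\tilde{\rho}} - (n-1)$ on $S_t$. Then
\[\int_{S_t} \rho f \zeta \geq \frac{\mathcal{I}}{P} - o(1).\]
\end{lemma}

\textbf{Proof.}
Multiply (\ref{conformal.R}) by $f$, and use Proposition \ref{good.slice} (i) and (\ref{omega}). This gives
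\begin{align*}
f\Delta_\rho(U^{n-1}) - U^{n-1}\Delta_\rho f &\geq \frac{f}{2} \, \big( n(n-1) \, U^{n+1} + (R-2n) \, U^{n-1} \big) \\
&\geq -\omega f.
\end{align*}
We integrate against $\rho$. By (\ref{conformal.H}), the result is
\[\int_{\partial Y} \rho f U^{n-1} \big( U\tilde{H}_{\partial Y,\tilde{\rho}} - H_{\partial Y,\rho} - \partial_\mu \log f \big) \geq -\int_Y \omega\rho f.\]
On $\partial_- Y$ we have $U\tilde{H}_{\partial Y,\tilde{\rho}} = -\kappa_L/\rho$, so the integrand is nonpositive there by Proposition \ref{good.slice} (ii). On $S_t$ we have $U=1$. The claim now follows from Proposition \ref{good.slice} (iii). \qed \\

It remains to turn this integral bound into a pointwise one. We do so by moving the boundary, a device also used in \cite{CGNP,BH1}.

Regard $\zeta$ as a function on $(T',L^2\gamma')$, and let $\bar{\zeta}$ be its mean value. By Lemma \ref{yamabe}, the pair $(\tilde{g},\tilde{\rho})$ satisfies (\ref{Y.asymptotics}) for $r \geq L/2$. So $\zeta$ and its derivatives are $O(L^{-q})$. On $S_t$ we have $\rho f \, d\mathrm{vol}_g = L^n (1+O(L^{-q})) \, d\mathrm{vol}_{\gamma'}$. Since $P|T'| = |T|$ and $2q>n$, Lemma \ref{total.mean.curvature} implies
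\begin{equation}
\label{mean.value}
L^n \, |T| \, \bar{\zeta} \geq \mathcal{I} - o(1).
\end{equation}

Let $\phi$ solve $\Delta\phi = \zeta-\bar{\zeta}$ on $(T',L^2\gamma')$, with $\max\phi=0$. Elliptic estimates on the fixed torus $(T',\gamma')$ give $\phi = O(L^{2-q})$ and $|\nabla\phi| = O(L^{1-q})$. Local Schauder estimates then give $|D^2\phi| = O(L^{1-q})$. Note that $q>2$. Put
\[Y' = Y \setminus \{r>Le^\phi\}, \qquad \partial_+ Y' = \{r=Le^\phi\}.\]
For the hyperbolic metric and the weight $r$, the weighted mean curvature of $\partial_+ Y'$ is
\[n-1-e^{-2\phi}\Delta\phi + O(|\nabla\phi|^2) = n-1-\zeta+\bar{\zeta}+O(L^{2-2q}).\]
Passing to $(\tilde{g},\tilde{\rho})$ adds a term which depends smoothly on the $2$-jet of $\phi$. This term has derivatives of size $O(L^{-q})$, and it equals $\zeta$ when the jet vanishes. It is therefore $\zeta+O(L^{2-2q})$. As $2q-2 = 2n-\frac{5}{2} > n$, we conclude that
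\[\tilde{H}_{\partial Y',\tilde{\rho}} = n-1+\bar{\zeta}+o(L^{-n}) \quad \text{on $\partial_+ Y'$.}\]

We now apply Proposition \ref{systolic.inequality} to $(Y',\tilde{g},\tilde{\rho})$, with $\kappa_L$ in place of $\kappa$. The maps $\theta_i$ are pulled back from $\Omega$. On $\partial_+ Y'$ we have $\tilde{\rho} = (1+o(1))L$. Each closed curve in $\partial_+ Y'$ that is homologous to a non-zero multiple of the $\theta_0$-circle has length at least $(1-o(1))L\sigma$. Since $\kappa \geq 2\pi/\sigma$, all hypotheses hold for some $k = (\kappa+o(1))/L$. It follows that
\[L^n \bar{\zeta} \leq \frac{1}{2} \Big( \frac{2\kappa}{n} \Big)^n + o(1).\]
Together with (\ref{mean.value}) and Proposition \ref{existence.of.rho} (iv), this yields
\[\kappa A - \frac{m}{2} \leq \frac{1}{2} \Big( \frac{2\kappa}{n} \Big)^n |T| + o(1).\]
Letting $L \to \infty$ proves (\ref{family}). Inequality (\ref{main.inequality}) is the case $\kappa = 2\pi/\sigma$. \qed

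\begin{remark}
If $\theta_0$ also extends to $M$, then Stokes' theorem rules out a connected boundary in Case 1 of Proposition \ref{systolic.inequality}. The hypothesis on lengths is then not needed, and (\ref{family}) holds for all $\kappa>0$. For this topology, one obtains the comparison with the Kottler metrics for every value of $A$.
\end{remark}

\section{Proof of Theorem \ref{sharpness}}
\label{proof.sharpness}

We join a long piece of the soliton to a long piece of a Kottler metric, and show that the two interfaces cost a bounded amount of mass.

Let $\gamma' = (\frac{\sigma}{2\pi})^2 d\theta_0^2 + d\theta_1^2 + \hdots + d\theta_{n-3}^2$ on $T'$, and let $\gamma = \gamma'+dx^2$. For $s>0$, put $\Upsilon_s = r \, (1+\frac{1}{4}s^n r^{-n})^{\frac{2}{n}}$, where $r \geq 2^{-\frac{2}{n}}s$. Let $r_+ = \max\{r_*,a^{\frac{1}{n-1}}\}$. The Kottler metric and the soliton are
\begin{align*}
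g_{\mathrm{K}} &= r^{-2}dr^2 + \Upsilon_{r_+}^2 \gamma, \\
g_{\mathrm{HM}} &= r^{-2}dr^2 + \Upsilon_{r_*}^2 \gamma - r_*^n \, \Upsilon_{r_*}^{2-n} \Big( \frac{\sigma}{2\pi} \Big)^2 d\theta_0^2.
\end{align*}
Both have scalar curvature $-n(n-1)$. The first has a totally geodesic boundary with metric $r_+^2\gamma$, and satisfies $n\tr_\gamma(Q) = (n-1)r_+^n$. The second closes up smoothly, and satisfies $n\tr_\gamma(Q) = -r_*^n$.

\textit{Step 1: Gluing.} Remove from $\mathbb{R}^2 \times [-2,2]$ a solid cylinder with one rounded end, whose cross-section at height $x$ is a fixed disk for $x \geq 0$ and is empty for $x \leq -\frac{1}{2}$. Let $Z$ be the product of the remaining set with $T^{n-3}$. Fix a metric on $Z$ which equals $g_{\mathrm{HM}}$ for $x \leq -1$, equals $g_{\mathrm{K}}$ for $x \geq 1$, and has the form $\chi(x) g_{\mathrm{K}} + (1-\chi(x)) g_{\mathrm{HM}}$ for large $r$. After a change on a compact set, we may assume that the boundary of the cylinder is totally geodesic.

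The scalar curvature of $Z$ is $-n(n-1)+O(r^{-n-2})$. Indeed, a term $r^{2-n}Q$ does not affect the scalar curvature at order $r^{-n}$, and the level sets of $r$ have intrinsic curvature $O(r^{-n-2})$.

Choose $l_j,l_j' \to \infty$ with $l_j/(l_j+l_j') \to \vartheta := a \, r_+^{1-n} \in (0,1]$. Join cyclically a copy of $Z$, a Kottler piece of length $l_j$ in the $x$-direction, the mirror image of $Z$, and a soliton piece of length $l_j'$. Call the result $(M_j,g_j)$. It has the topology required in Definition \ref{def.exterior}, and the $\theta_0$-circle is contractible. From now on, constants are independent of $j$.

\textit{Step 2: Correcting the scalar curvature.} We have $R_{g_j} \geq -n(n-1)-e$, where $e \geq 0$ is a fixed smooth function supported in the two copies of $Z$. We may assume that $r^{n+2}e$ depends only on $x$ when $r$ is large. For a constant $C_0$, let $w \geq 0$ solve
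\[-\Delta w + nw = C_0 \, e, \qquad \partial_\eta w = 0 \quad \text{on $\partial M_j$,} \qquad w \to 0 \quad \text{as $r \to \infty$.}\]
Put $\hat{g}_j = (1+w)^{\frac{4}{n-2}} g_j$ and $p = \frac{n+2}{n-2}$. Then
\begin{align*}
(1+w)^p \, (R_{\hat{g}_j}+n(n-1)) &\geq \frac{4(n-1)}{n-2} \, C_0 \, e - (1+w) \, e \\
&\quad + n(n-1) \big( (1+w)^p-1-pw \big).
\end{align*}
The last term is nonnegative and superlinear in $w$, and $e$ is bounded. So the right side is nonnegative if $C_0$ is a large constant. The boundary remains minimal.

The metric $g_j$ is smoothly conformally compact. By \cite{MM}, $r^n w$ extends smoothly to infinity, with boundary value $w_\infty \geq 0$. In the coordinate $\hat{r} = r \, (1-\frac{2}{n(n-2)} w_\infty r^{-n})$, the metric $\hat{g}_j$ has the asymptotics of Definition \ref{def.exterior}. Its tensor $Q$ exceeds that of $g_j$ by $\frac{4(n+1)}{n(n-2)} \, w_\infty \gamma$. Thus $(M_j,\hat{g}_j)$ is an exterior.

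\textit{Step 3: Mass and area.} Let $V$ be the function (\ref{V}), extended as a constant. We can choose $r_1$ independently of $j$ so that $\Delta V \leq nV$ on $(M_j,g_j)$. Green's formula gives
\[(n+1) \int_{T^{n-1}} w_\infty \, d\mathrm{vol}_\gamma \leq C_0 \int_{M_j} Ve \leq C.\]
Therefore the mass of $\hat{g}_j$ satisfies
\[m_j \leq |T'| \, \big( (n-1) \, r_+^n \, l_j - r_*^n \, l_j' \big) + C.\]
An enclosing hypersurface meets every radial ray in the Kottler piece. The radial projection to the boundary does not increase $g_j$-area, and $\hat{g}_j \geq g_j$. So $A_j \geq |T'| \, r_+^{n-1} l_j$. The torus at infinity has volume $|T_j| = |T'| \, (l_j+l_j'+8)$. Hence
\[\liminf_{j \to \infty} \frac{A_j}{|T_j|} \geq a, \qquad \limsup_{j \to \infty} \frac{m_j}{|T_j|} \leq \vartheta (n-1) r_+^n - (1-\vartheta) r_*^n = \mathcal{M}(a).\]
The function $\mathcal{M}$ is continuous and strictly increasing. By Corollary \ref{profile}, both quotients converge to the stated limits. \qed

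\appendix

\section{The first variation of the contact angle}

\begin{lemma}
\label{boundary.identity}
Let $\Omega$ be a Riemannian manifold with a positive function $\rho$. Let $Y$ be a $\rho$-stationary hypersurface which meets $\partial\Omega$ transversally along $S \subset \partial Y$, and let $\eta,\xi,\mu,\nu,\alpha$ be related as in (\ref{angle}). Consider a variation of $Y$ which keeps $S$ in $\partial\Omega$, has normal speed $f$, and has velocity $a\xi$ along $S$. Then
\[fH_{\partial Y,\rho} + \partial_\mu f = a \, H_{\partial\Omega,\rho} + \dot{\alpha} \quad \text{on $S$.}\]
\end{lemma}

\textbf{Proof.}
Let $h_Y$ and $h_{\partial\Omega}$ denote the second fundamental forms. Since $\xi = \cos\alpha \, \nu + \sin\alpha \, \mu$, we have $f = a\cos\alpha$ on $S$. The variation of the unit normal satisfies
\[\langle \dot{\nu},\mu \rangle = -\partial_\mu f + a\sin\alpha \, h_Y(\mu,\mu).\]
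Differentiating (\ref{angle}) instead gives $\langle \dot{\nu},\mu \rangle = -\dot{\alpha} - a \, h_{\partial\Omega}(\xi,\xi)$. Hence
\[\partial_\mu f = \dot{\alpha} + a \, h_{\partial\Omega}(\xi,\xi) + a\sin\alpha \, h_Y(\mu,\mu).\]
For a vector field $X$ normal to $S$, put $\mathcal{H}(X) = \Div_S X + X(\log\rho)$. This expression is tensorial in $X$. We have
\[H_{\partial Y,\rho} = \mathcal{H}(\mu), \qquad H_{\partial\Omega,\rho} = \mathcal{H}(\eta) + h_{\partial\Omega}(\xi,\xi), \qquad h_Y(\mu,\mu) = -\mathcal{H}(\nu),\]
where the last identity holds because $Y$ is $\rho$-stationary. Therefore
\[fH_{\partial Y,\rho} + \partial_\mu f = \dot{\alpha} + a \, h_{\partial\Omega}(\xi,\xi) + a \, \mathcal{H}(\cos\alpha \, \mu - \sin\alpha \, \nu).\]
Since $\cos\alpha \, \mu - \sin\alpha \, \nu = \eta$, this is the stated formula. \qed

\end{document}
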